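\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[matrix,arrow]{xy}

\numberwithin{equation}{section}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{example}[equation]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Br}{\mathrm{Br}}

\title{Elliptic structures on uniruled varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify, up to a bounded family in each dimension, the
birational transformations of uniruled varieties into elliptic
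fibrations. In particular, the elliptic structures on birationally
rigid Fano varieties of a given dimension are bounded.
\end{abstract}

\maketitle

\section{Introduction.}
\label{section:introduction}

Let $X$ be a complex projective variety of dimension $n$. An
\emph{elliptic structure} on $X$ is a dominant rational map
$f\colon X\dasharrow Z$ whose general fiber is birational to a
smooth curve of genus one. It need not have a section, and its
\emph{index} is the least degree of a multisection. Two elliptic
structures are \emph{equivalent} if they fit into a commutative
diagram
$$
\xymatrix{
X\ar@{-->}[d]_{f}\ar@{-->}[rr]&&X^{\prime}\ar@{-->}[d]^{f^{\prime}}\\
Z\ar@{-->}[rr]&&Z^{\prime}}
$$
whose horizontal arrows are birational.

For rational surfaces the classification goes back to Bertini. A
modern proof is given in \cite{Do66}.

\begin{theorem}
\label{theorem:Bertini} Every elliptic structure on a rational
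surface is equivalent to a Halphen pencil, that is, to a pencil of
plane curves of degree $3m$ and geometric genus one with nine base
points of multiplicity $m$, possibly infinitely near.
\end{theorem}

In higher dimensions, elliptic structures have been classified on
particular birationally rigid\footnote{A Fano variety of Picard
rank $1$ with terminal $\QQ$-factorial singularities is
\emph{birationally solid} if it is not birational to a Mori fiber
space over a base of positive dimension. It is \emph{birationally
rigid} if it is, up to isomorphism, the only Mori fiber space in
its birational class.} varieties, one family at a time. The paper
\cite{Ch07} does this for general members of the $95$ families of
weighted Fano threefold hypersurfaces (see also \cite{ChPa06},
\cite{Ry06}, \cite{ChTs26}). Such structures are used to study the
group $\mathrm{Bir}(X)$ and the potential density of rational
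points. The lists obtained in these papers are
bounded\footnote{A set of elliptic structures is \emph{bounded} if
there are morphisms $\mathcal{X}\to\mathcal{Z}\to S$ of schemes of
finite type over $\CC$ such that each of them is equivalent to
$\mathcal{X}_{s}\to\mathcal{Z}_{s}$ for some closed point $s\in
S$. Bounded sets of varieties, divisors or morphisms are defined in
the same way, with isomorphism in place of equivalence.}, whereas
Halphen pencils have arbitrarily large index.

We look for an analogue of Theorem~\ref{theorem:Bertini} that
covers all uniruled varieties. Here are three sources of elliptic
structures on them.

\begin{example}
\label{example:Halphen} Let $X$ be a smooth hypersurface of degree
$6$ in $\PP(1,1,1,2,3)$. Take a smooth fiber $C$ of the projection
$X\dasharrow\PP^{2}$, with the base point of the projection as its
origin, and a point $Q\in C$ of order $m$. The curve $C$ is the
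base locus of a pencil of del Pezzo surfaces of degree $1$. The
blow up of $Q$ on a general surface of this pencil has an elliptic
fibration with a fiber $mC$. These fibrations form an elliptic
structure on $X$ whose index is divisible by $m$.
\end{example}

\begin{example}
\label{example:quotient} Let a finite group $G$ act faithfully on
a curve $E$ of genus one and on a rationally connected variety $W$
of positive dimension. Then
$$
(E\times W)/G\longrightarrow W/G
$$
is an elliptic structure. For instance, let $j(E)=0$, and let
$G=E[m]\rtimes\mu_{3}$ act on $W=\PP^{2}$ by diagonal matrices and
cyclic permutations. We get a rationally connected threefold with
fibers of multiplicity $m$ over the image of the coordinate
triangle.
\end{example}

\begin{example}
\label{example:bounded} The projections of smooth quartic
threefolds from lines, the projections of general hypersurfaces of
degree $12$ in $\PP(1,1,1,4,6)$ to $\PP^{2}$, and the other maps
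listed in \cite{Ch07} form a bounded set of elliptic structures.
\end{example}

Our main result says that every elliptic structure on a uniruled
variety is assembled from structures of these three kinds. By a
\emph{fibration} we mean a dominant rational map with geometrically
integral generic fiber.

\begin{theorem}
\label{theorem:main} For every $n$ there is a bounded set
$\mathfrak{B}_{n}$ of elliptic structures with the following
property. Let $f\colon X\dasharrow Z$ be an elliptic structure on
a variety of dimension $n$. Then $X$ is uniruled if and only if
there is a fibration $Z\dasharrow T$ with $0\leqslant\dim T<\dim
Z$ such that, for very general $t\in T$, the elliptic structure
$X_{t}\dasharrow Z_{t}$ is equivalent to
\begin{itemize}
\item[(a)] a Halphen pencil, or
\item[(b)] a quotient structure of Example~\ref{example:quotient}, or
\item[(c)] a member of $\mathfrak{B}_{n}$.
\end{itemize}
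\end{theorem}

\begin{corollary}
\label{corollary:index} If $X$ is uniruled and the index of $f$
exceeds a constant depending only on $n$, then one of the cases
\textup{(a)} and \textup{(b)} occurs.
\end{corollary}

\begin{corollary}
\label{corollary:solid} The set of all elliptic structures on all
birationally solid Fano varieties of dimension $n$ is bounded. In
particular, their indices are bounded.
\end{corollary}

\begin{corollary}
\label{corollary:rigid} There is a constant $\kappa(n)$ with the
following property. For every elliptic structure $f$ on a
birationally rigid Fano variety $X$ of dimension $n$ there is
$\sigma\in\mathrm{Bir}(X)$ such that $f\circ\sigma$ is given, up
to a birational map of the base, by a linear system
$\mathcal{M}\sim_{\QQ}-\kappa K_{X}$ with
$\kappa\leqslant\kappa(n)$.
\end{corollary}

Thus the boundedness found in \cite{Ch07} holds for every
birationally rigid Fano variety. We do not enumerate
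$\mathfrak{B}_{n}$ or compute the constants, so the theorem does
not replace the explicit lists.

The closest earlier results concern Calabi--Yau varieties. Their
elliptic structures are bounded by \cite{Gr94} in dimension three,
and by \cite{BDS24} and \cite{EFGMS} in higher dimensions. From
\cite{Gr94} and \cite{DoGr94} we take the plan of bounding first
the base, then the Jacobian, and then its torsors by means of the
Brauer group. On a Calabi--Yau variety the canonical bundle
formula gives an equality, which bounds the multiplicities of the
fibers. On a uniruled variety it gives only an inequality, which
does not. We show that a torsor of large order forces a
logarithmic $2$-form on the Jacobian, and that this form yields
either a further fibration or a quotient structure.

The role of the inequality is already visible for surfaces.

\begin{proposition}
\label{proposition:surfaces} An elliptic structure on a uniruled
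surface is of type \textup{(a)} or \textup{(b)}.
\end{proposition}

\begin{proof}
Let $X\to Z$ be relatively minimal, with multiple fibers of
multiplicities $m_{i}$. Since $K_{X}$ is not pseudo-effective,
Kodaira's formula gives
$$
2g(Z)-2+\chi(\OO_{X})+\sum\Big(1-\frac{1}{m_{i}}\Big)<0.
$$
So $Z\cong\PP^{1}$ and $\chi(\OO_{X})\in\{0,1\}$. If
$\chi(\OO_{X})=1$, then $X$ is rational and
Theorem~\ref{theorem:Bertini} applies. If $\chi(\OO_{X})=0$, then
the Jacobian has no singular fibers. By
Lemma~\ref{lemma:isotrivial}, the surface $X$ is birational to
$(E\times W)/G$, where $W\to Z$ has ramification indices $m_{i}$.
The Hurwitz formula gives $W\cong\PP^{1}$.
\end{proof}

Section~\ref{section:preliminaries} collects the tools. In
Section~\ref{section:start} we reduce Theorem~\ref{theorem:main}
to elliptic structures over a bounded set of Fano varieties.
Sections~\ref{section:small}, \ref{section:large} and
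\ref{section:constant} treat the cases that arise, and
Section~\ref{section:corollaries} derives the corollaries.

\section{Preliminaries.}
\label{section:preliminaries}

Let $k$ be a finitely generated extension of $\CC$, and fix an
isomorphism $\bar{k}\cong\CC$. Varieties over $k$ are
geometrically integral. Uniruledness and rational connectedness
refer to $\bar{k}$, while $\QQ$-factoriality and the Picard rank
refer to $k$. The results of \cite{BCHM} hold over $k$ by
spreading out. Given an ample divisor $H$ on a normal projective
variety of dimension $d$, we write $\deg D=D\cdot H^{d-1}$ for a
Weil divisor $D$, and similarly for torsion-free sheaves. Sheaves
of forms on a normal variety are considered outside a closed
subset of codimension two.

Let $f\colon X\dasharrow Z$ be an elliptic structure over $k$, and
put $K=k(Z)$. The generic fiber is birational to a torsor under an
elliptic curve
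$$
J\colon\ y^{2}=x^{3}+ax+b
$$
over $K$. Let $\xi\in H^{1}(K,J)$ be its class, let $j$ be the
$j$-invariant of $J$, and put $\delta=4a^{3}+27b^{2}$. A
\emph{model} is a normal projective variety with function field
$K$. For a prime divisor $P$ on a model, let $K_{P}$ be the
fraction field of the strict henselization of its local ring. We
attach three numbers to $P$.
\begin{itemize}
\item The integer $\ell_{P}$ is the least $\ell$ such that
$\ord_{P}(a)+4\ell\geqslant 0$ and $\ord_{P}(b)+6\ell\geqslant 0$.
\item The number $\lambda_{P}$ is defined by
$\ord_{P}(\delta)+12\ell_{P}=12\lambda_{P}+\max\{0,-\ord_{P}(j)\}$.
\item The integer $m_{P}$ is the order of $\xi$ in $H^{1}(K_{P},J)$.
\end{itemize}

The following facts are due to Kodaira, Ogg and Shafarevich (see
Chapter~V in \cite{CoDo89}). We have
$12\lambda_{P}\in\{0,\ldots,11\}$, and $\lambda_{P}>0$ exactly when
$J$ has additive reduction at $P$. We then call $P$
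\emph{additive}. The number $m_{P}$ is the multiplicity of the
fiber over $P$ of the minimal regular model of the torsor, and
$m_{P}=1$ if $P$ is additive. Hence
$$
b_{P}=\lambda_{P}+1-\frac{1}{m_{P}}
$$
lies in the set
$\Phi=\{0,\frac{1}{12},\ldots,\frac{11}{12}\}\cup\{1-\frac{1}{m}\,:\,m\geqslant
1\}$. In particular, $b_{P}<1$. On a model $Z$ put
$$
L_{Z}=\sum\ell_{P}P,\qquad
B_{Z}=\sum\Big(1-\frac{1}{m_{P}}\Big)P,\qquad
\KK_{Z}=K_{Z}+L_{Z}+B_{Z}.
$$
Over the points of codimension one, the canonical class of the
minimal regular model is the pull-back of $\KK_{Z}$. The
discriminant $\delta$ is a section of $\OO(12L_{Z})$, so
\begin{equation}
\label{equation:boundary}
\KK_{Z}\sim_{\QQ}K_{Z}+\sum b_{P}P+\frac{1}{12}M,
\end{equation}
where $M$ is any member of the pencil given by $j$, and $M=0$ if
$j\in k$.

\begin{lemma}
\label{lemma:negative} If $\deg\KK_{Z}<0$ for some model $Z$ and
some ample divisor, then $X$ is uniruled.
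\end{lemma}

\begin{proof}
Work over $\bar{k}$, and let $X\to Z$ be a morphism with $X$
smooth and projective. Let $\Gamma\subset Z$ be a general complete
intersection curve. Its preimage $S$ is a smooth surface. The
push-forward of $K_{X}\vert_{S}$ to the relatively minimal model
of $S$ is numerically $\KK_{Z}\cdot\Gamma$ times a fiber. So a
general very ample curve on this model gives a curve on $X$ that
meets $K_{X}$ negatively. Such curves pass through a general point
of $X$, and $X$ is uniruled by \cite{MiMo86}.
\end{proof}

\begin{lemma}
\label{lemma:not-psef} If $X$ is uniruled, then there is a smooth
model $Z$ such that $j$ is a morphism, $\sum b_{P}P$ has simple
normal crossings, and $\KK_{Z}$ is not pseudo-effective.
\end{lemma}

\begin{proof}
Represent $f$ by a morphism $X_{0}\to Z_{0}$ of smooth projective
varieties. By flattening and resolution, there is a smooth model
$Z$ over $Z_{0}$ with the first two properties such that the main
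component of $X_{0}\times_{Z_{0}}Z$ is flat over $Z$. Let $X$ be a
resolution of this component. Then
$$
K_{X}\sim_{\QQ}f^{*}\KK_{Z}+A+A^{\prime},
$$
where $A$ is effective and $f(\mathrm{Supp}\,A^{\prime})$ has
codimension at least two. By flatness, $A^{\prime}$ is exceptional
over $X_{0}$. A general free rational curve on $X_{0}$ avoids any
given subset of codimension two (see II.3.7 in \cite{Ko96}). Its
lift $C\subset X$ satisfies $K_{X}\cdot C<0$, $A\cdot C\geqslant
0$ and $A^{\prime}\cdot C=0$. Thus $\KK_{Z}$ is negative on a
covering family of curves.
\end{proof}

\begin{lemma}
\label{lemma:isotrivial} Suppose that $j\in k$, and let $Z$ be a
model. There is a Galois extension $K^{\prime}/K$, finite over
$K\bar{k}$, with the following properties. The group
$G=\mathrm{Gal}(K^{\prime}/K\bar{k})$ acts faithfully on a curve
$E$ of genus one, and $f$ is equivalent over $\bar{k}$ to
$(E\times W)/G\to W/G$, where $W$ is the normalization of
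$Z_{\bar{k}}$ in $K^{\prime}$. If $P$ is not additive, then the
ramification index of $W$ over $P$ is $m_{P}$.
\end{lemma}

\begin{proof}
Choose $r\geqslant 3$ with $r\xi=0$, and lift $\xi$ to a
$J[r]$-torsor over $K$. Let $K^{\prime}$ be generated over
$K\bar{k}$ by the points of this torsor. Over $K\bar{k}$, the
curve $J$ is the twist of a constant curve $E$ by a character with
values in $\mathrm{Aut}(E,0)$, a group which acts faithfully on
$E[r]$. So $G$ embeds into $E[r]\rtimes\mathrm{Aut}(E,0)$, and the
generic fiber of $f$ is the corresponding twist of $E$. If $P$ is
not additive, then $J$ has good reduction at $P$ and $J(K_{P})$ is
divisible. Hence $H^{1}(K_{P},J[r])\to H^{1}(K_{P},J)$ is
injective, and the inertia group has order $m_{P}$.
\end{proof}

The next result is Theorems~1.4 and 1.5 in \cite{HMX14}.

\begin{theorem}
\label{theorem:ACC} Let $I\subset[0,1]$ satisfy the descending
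chain condition, and fix $d$. There is a finite set $I_{0}$ with
the following property. Let $(V,\Delta)$ be a projective log
canonical pair of dimension at most $d$ with coefficients in $I$.
If $K_{V}+\Delta\equiv 0$, then all coefficients lie in $I_{0}$.
In any case, the coefficient of every component that contains a
non-klt center lies in $I_{0}$.
\end{theorem}

It allows one to round up large coefficients, as in \cite{Bi19}.

\begin{lemma}
\label{lemma:rounding} For every $d$ there is
$\epsilon\in(0,\frac{1}{2})$ with the following property. Let $V$
be a $\QQ$-factorial projective variety over $k$ of Picard rank
$1$ and dimension at most $d$. Let $(V,\Delta)$ be a klt pair with
coefficients in $\Phi\cup(1-\epsilon,1)$ such that
$-(K_{V}+\Delta)$ is ample. Define $\Delta^{\sharp}$ by raising to
$1$ all coefficients greater than $1-\epsilon$. Then
$-(K_{V}+\Delta^{\sharp})$ is nef.
\end{lemma}

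\begin{proof}
Take counterexamples for a sequence $\epsilon_{i}\to 0$. In each
of them $K_{V}+\Delta^{\sharp}$ is ample. Put
$\Delta_{s}=\Delta+s(\Delta^{\sharp}-\Delta)$, and take the least
$s>0$ such that either $(V,\Delta_{s})$ is not klt or
$K_{V}+\Delta_{s}\equiv 0$. Then $s<1$, the pair $(V,\Delta_{s})$
is log canonical, and its non-klt centers lie in the support of
$\Delta^{\sharp}-\Delta$. The coefficients of all these pairs
satisfy the descending chain condition. By
Theorem~\ref{theorem:ACC}, the finite set $I_{0}$ meets
$(1-\epsilon_{i},1)$ for every $i$, which is impossible.
\end{proof}

The following theorem is proved in \cite{Bi21}.

\begin{theorem}
\label{theorem:BAB} For fixed $d$ and $\epsilon>0$, the complex
Fano varieties of dimension $d$ whose log discrepancies are at
least $\epsilon$ form a bounded set.
\end{theorem}

The following theorem is proved in \cite{Mi87} (see also
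\cite{KST07}).

\begin{theorem}
\label{theorem:Miyaoka} A normal complex projective variety is
uniruled if its tangent sheaf has a subsheaf of positive degree
with respect to some ample divisor.
\end{theorem}

\begin{lemma}
\label{lemma:covers} A bounded set of smooth complex varieties
contains only finitely many homeomorphism types. The \'etale covers of
a given degree of its members form a bounded set, and so do the
torsors under a given finite group.
\end{lemma}

\begin{proof}
By Corollaire~5.1 in \cite{Ve76}, a family of varieties is
topologically locally trivial over a dense open subset of its
base. The geometric generic fiber has finitely many covers of a
given degree. They spread out after a generically finite base
change, and then specialize to all covers of that degree of a
general fiber. The same holds for torsors. Now use noetherian
induction.
\end{proof}

A regular form on a smooth variety $V$ is \emph{logarithmic} if it
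has logarithmic poles on one, hence every, compactification with
simple normal crossing boundary. By \cite{De71}, such forms are
closed and are preserved by pull-back under morphisms, and the
logarithmic $p$-forms are identified with $F^{p}H^{p}(V,\CC)$. The
Hodge types $(r,s)$ of $H^{p}(V)$ satisfy $r,s\leqslant p\leqslant
r+s$, and $W_{p}H^{p}(V)$ is the image of the cohomology of a
smooth compactification.

The last lemma expresses the known principle that base points of
the leaves are log canonical centers of a foliation (cf.
\cite{Dr17}).

\begin{lemma}
\label{lemma:base-locus} Let $V$ be a complex klt variety, and let
$g\colon V\dasharrow T$ be a fibration over a smooth projective
curve. Let $\pi\colon\bar{V}\to V$ be its normalized graph, and
let $\FF$ and $\bar{\FF}$ be the foliations by fibers on $V$ and
$\bar{V}$. If $K_{\FF}$ is $\QQ$-Cartier, then
$$
K_{\bar{\FF}}+\sum Q\leqslant\pi^{*}K_{\FF},
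$$
where $Q$ runs over the $\pi$-exceptional prime divisors. Each $Q$
dominates $T$.
\end{lemma}

\begin{proof}
The variety $\bar{V}$ is finite over its image in $V\times T$. So
$C=\pi(Q)$ has codimension two, and $Q\to C\times T$ is finite and
surjective. Near a general point of $C$, the variety $V$ is
analytically the quotient of a smooth germ by a finite group
acting freely in codimension one (Proposition~9.3 in \cite{GKKP}).
The divisors $K_{\FF}$ and $K_{\bar{\FF}}+Q$ pull back to their
analogues on this cover at the general points of $C$ and $Q$,
because $Q$ dominates $T$. So we may assume that $V$ is smooth.

Choose coordinates $x_{1},x_{2},y_{3},\ldots,y_{d}$ such that
$C=\{x_{1}=x_{2}=0\}$ and
$s=\ord_{Q}(x_{1})\leqslant\ord_{Q}(x_{2})$. Let $z$ be an
equation of $Q$ and $t$ a coordinate on $T$. Then
$z,t,y_{3},\ldots,y_{d}$ are coordinates at a general point of
$Q$. Let $w$ be a $1$-form without divisorial zeros that defines
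$\FF$. It vanishes along $C$, since otherwise $\FF$, and hence
$g$, would be regular at a general point of $C$. Let $\mu$ and
$\nu$ be the orders along $Q$ of $dx_{1}\wedge dx_{2}\wedge dy$
and of $w/dt$, where $dy=dy_{3}\wedge\cdots\wedge dy_{d}$. The
coefficient of $Q$ in $K_{\bar{\FF}}-\pi^{*}K_{\FF}$ is $\mu-\nu$.
We have
$$
w\wedge dx_{1}\wedge dy=h\,dx_{1}\wedge dx_{2}\wedge dy
$$
with $h\in(x_{1},x_{2})$. Comparing orders along $Q$, we get
$\nu+s-1\geqslant s+\mu$. Thus $\mu-\nu\leqslant -1$.
\end{proof}

\section{Reduction to a Fano base.}
\label{section:start}

Let $f\colon X\dasharrow Z$ be an elliptic structure over $k$.
Call it \emph{primitive} if $X$ is uniruled and there is no
fibration $Z\dasharrow T$ over $k$, with $0<\dim T<\dim Z$, such
that the generic fiber of $X\dasharrow T$ is uniruled.

Given an elliptic structure on a complex uniruled variety of
dimension $n$, choose a fibration $Z\dasharrow T$ such that the
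generic fiber of $X\dasharrow T$ is uniruled and $\dim T$ is
maximal. Then $\dim T<\dim Z$, and the induced structure over
$k=\CC(T)$ is primitive. Its base change to $\bar{k}$ differs from
a very general fiber by an isomorphism of fields. The types (a)
and (b) are invariant under $\mathrm{Aut}(\CC)$, and so is the set
$\mathfrak{B}_{n}$ constructed below. Hence it is enough to show
that a primitive structure of dimension at most $n$ becomes one of
(a), (b), (c) over $\bar{k}$.

From now on $f$ is primitive. By
Proposition~\ref{proposition:surfaces}, we may assume that $d=\dim
Z\geqslant 2$. Let $\epsilon$ be given by
Lemma~\ref{lemma:rounding} for dimension $n-1$.

\begin{proposition}
\label{proposition:model} There is a $\QQ$-factorial model $Z$ of
Picard rank $1$, with log discrepancies at least $\epsilon$, such
that $-\KK_{Z}$ is ample.
\end{proposition}

\begin{proof}
The numbers $\ell_{P}$ and $m_{P}$ depend only on the valuation of
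$K$. So $\KK_{Z}$ is compatible with birational contractions and
with restriction to the generic fiber of a fibration.

Start with the model of Lemma~\ref{lemma:not-psef}. For general
$M$, the boundary in (\ref{equation:boundary}) is klt. By
Corollary~1.3.3 in \cite{BCHM}, a minimal model program for this
pair ends with a Mori fiber space $Z_{0}\to T_{0}$. The generic
fiber of $X\dasharrow T_{0}$ is uniruled by
Lemma~\ref{lemma:negative}, so $T_{0}$ is a point.

Put $\Delta_{0}=\sum b_{P}P+\frac{1}{12}M$ on $Z_{0}$. Fix a log
resolution of $(Z_{0},\sum b_{P}P)$ on which $j$ is a morphism.
Choose $M$ anew, as a fiber of $j$ that is general on this
resolution. Then $(Z_{0},\Delta_{0})$ is still klt, and a divisor
whose center on the resolution lies in this fiber has log
discrepancy at least $\frac{11}{12}$.

Only finitely many exceptional divisors have log discrepancy less
than $\epsilon$ with respect to $(Z_{0},\Delta_{0})$. By
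Corollary~1.4.3 in \cite{BCHM}, there is a $\QQ$-factorial model
$Z_{1}\to Z_{0}$ that extracts exactly these divisors. Let
$K_{Z_{1}}+\Delta_{1}$ be the pull-back of $K_{Z_{0}}+\Delta_{0}$.
Then $\Delta_{1}$ is effective, so $Z_{1}$ has log discrepancies
at least $\epsilon$. By the choice of $M$, its proper transform is
a member of the pencil given by $j$ on $Z_{1}$. Therefore
$\Delta_{1}$ differs from the boundary in
(\ref{equation:boundary}) only along the extracted divisors, where
its coefficients exceed $1-\epsilon$.

Choose a general effective divisor
$A\sim_{\QQ}-(K_{Z_{1}}+\Delta_{1})$. It is big, and
$(Z_{1},\Delta_{1}+A)$ is klt. A minimal model program for
$K_{Z_{1}}$ ends with a Mori fiber space $Z\to T_{1}$, and $Z$ has
log discrepancies at least $\epsilon$. Let $\Delta$ and
$A^{\prime}$ be the images of $\Delta_{1}$ and $A$. Since
$K_{Z_{1}}+\Delta_{1}+A\sim_{\QQ}0$, the pair
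$(Z,\Delta+A^{\prime})$ is klt. Since $A^{\prime}$ is big, the
divisor $-(K_{Z}+\Delta)$ is ample on the generic fiber $V$ of
$Z\to T_{1}$.

By Lemma~\ref{lemma:rounding}, the divisor
$-(K_{Z}+\Delta^{\sharp})$ is nef on $V$. If
$\Delta^{\sharp}=\Delta$ on $V$, then
$\KK_{Z}\sim_{\QQ}K_{Z}+\Delta$ on $V$. Otherwise
$K_{Z}+\Delta^{\sharp}-\KK_{Z}$ is equivalent on $V$ to a non-zero
effective divisor, because all $b_{P}$ are less than $1$. In both
cases $-\KK_{Z}$ is ample on $V$. So $T_{1}$ is a point by
Lemma~\ref{lemma:negative}.
\end{proof}

Fix this model, and write $L=L_{Z}$ and $B=B_{Z}$. The variety $Z$
is Fano by (\ref{equation:boundary}). By
Theorem~\ref{theorem:BAB}, there are an integer $c=c(n)$ and a
very ample divisor $H$ on $Z_{\bar{k}}$ such that
\begin{equation}
\label{equation:bounds} H^{d}\leqslant c,\qquad
\deg(-K_{Z})\leqslant c,\qquad \deg(K_{Z}+L+B)<0.
\end{equation}
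Hence $0\leqslant\deg L\leqslant c$, and the support of $B$ has
degree at most $2c$.

\begin{lemma}
\label{lemma:gap} There are a constant $N_{1}=N_{1}(n)$ and an
integer $r\leqslant N_{1}$ such that
\begin{equation}
\label{equation:gap} \deg\big(K_{Z}+L+B_{0}+D\big)\leqslant 0,
\end{equation}
where $B_{0}=\sum_{m_{P}\leqslant r}(1-\frac{1}{m_{P}})P$ and
$D=\sum_{m_{P}>r}P$.
\end{lemma}

\begin{proof}
Put $r_{0}=1$, $r_{i+1}=2c\cdot r_{i}!$ and $N_{1}=r_{2c}$. For
some $i\leqslant 2c$, no $m_{P}$ lies in $(r_{i},r_{i+1}]$. Put
$r=r_{i}$. Then $\deg(B_{0}+D-B)\leqslant 2c/r_{i+1}=1/r!$. So the
left side of (\ref{equation:gap}) is less than $1/r!$, and it is
an integer multiple of $1/r!$.
\end{proof}

Over the smooth locus $Z_{\mathrm{reg}}$, the sections $a$ and $b$
of $\OO(4L)$ and $\OO(6L)$ define a Weierstrass model of $J$. Let
$$
q\colon\JJ\longrightarrow Z_{\mathrm{reg}}\setminus D
$$
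be its open subset that lies over $Z_{\mathrm{reg}}\setminus D$
and consists of smooth points of fibers. The morphism $q$ is
smooth, has geometrically irreducible fibers, and has a zero
section $o$. It is defined over $k$.

\section{Case of small order, bounded families.}
\label{section:small}

In this section we consider all complex elliptic structures of
dimension at most $n$ that have a model $Z$ with a very ample
divisor $H$ satisfying (\ref{equation:bounds}). The definitions of
$D$ and $\JJ$ apply to each of them. Let $U$ be the complement in
$Z_{\mathrm{reg}}$ of the support of $B$, of the zeros of the
section $\delta$, and, if $j$ is not constant, of the divisors
$j=0$ and $j=1728$. Let $J_{U}\to U$ be the elliptic scheme that
extends $J$.

\begin{lemma}
\label{lemma:Jacobians} The elliptic schemes $J_{U}\to U$ and the
varieties $\JJ$ form bounded sets.
\end{lemma}

\begin{proof}
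The variety $Z$ and the removed divisors have bounded degree. So
does the graph of $j$ in $Z\times\PP^{1}$, because $\deg
M\leqslant 12\deg L$. Hence the collections $(Z,U,D,j)$ form a
bounded set. On $U$, the function $j$ is either constant or omits
the values $0$, $1728$ and $\infty$. So $J_{U}$ is the twist of a
standard elliptic scheme with invariant $j$ by a torsor under
$\mu_{2}$, $\mu_{4}$ or $\mu_{6}$. The first claim now follows
from Lemma~\ref{lemma:covers}. In a family of such data, the
Weierstrass model of the generic member spreads out, and stays
minimal in codimension one over a dense open subset of the
parameter space. Noetherian induction gives the second claim.
\end{proof}

By Lemma~\ref{lemma:covers}, some positive integer $N_{2}=N_{2}(n)$ kills
the torsion of every $H^{3}(\JJ,\ZZ)$. Put
$$
N=N_{1}!\cdot N_{2}.
$$
Let $\mathfrak{B}_{n}$ be the set of those structures considered
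in this section for which $\deg L>0$ and $N\xi=0$.

\begin{proposition}
\label{proposition:bounded} The set $\mathfrak{B}_{n}$ is bounded.
Its members are uniruled and have index at most $N^{2}$.
\end{proposition}

\begin{proof}
Lift $\xi$ to a $J[N]$-torsor over $K$. If a prime divisor $P$
meets $U$, then $m_{P}=1$ and $J(K_{P})$ is divisible, so the
torsor is unramified at $P$. By purity it extends over $U$.
Twisting the multiplication by $N$ by this torsor, we get an
\'etale cover of $J_{U}$ of degree $N^{2}$ that is birational to
$X$ over $U$. These covers are bounded by
Lemmas~\ref{lemma:covers} and \ref{lemma:Jacobians}. The preimage
of the zero section has degree $N^{2}$ over $U$, and $X$ is
uniruled by Lemma~\ref{lemma:negative}.
\end{proof}

Thus $X_{t}$ is uniruled in all three cases of
Theorem~\ref{theorem:main}, which proves its ``if'' part.

\section{Case of large order, logarithmic forms.}
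\label{section:large}

We return to the primitive structure of
Section~\ref{section:start}, and work over $\bar{k}\cong\CC$
unless $k$ is mentioned. Throughout this section we assume that
$\deg L>0$ and that $N\xi\ne 0$ in $H^{1}(K\bar{k},J)$.

\begin{proposition}
\label{proposition:j-constant} The function $j$ is constant.
\end{proposition}

The proof takes three steps.

\begin{lemma}
\label{lemma:omega} There is a non-zero logarithmic $2$-form
$\omega$ on $\JJ$, defined over $k$, with $o^{*}\omega=0$.
\end{lemma}

\begin{proof}
For the facts on Brauer groups used here, see \cite{CTSk21}. Over
any extension $F$ of $K$, the group $H^{1}(F,J)$ is the kernel of
the evaluation $\Br(J_{F})\to\Br(F)$ at the origin. Let
$\alpha\in\Br(J_{K\bar{k}})$ correspond to $N_{1}!\,\xi$.

A vertical prime divisor of $\JJ$ is the closure of the fiber over
the generic point of a prime divisor $P\not\subset D$. Since
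$m_{P}\leqslant N_{1}$, the class $\alpha$ vanishes over $K_{P}$.
So its residue along this vertical divisor comes from
$H^{1}(\CC(P),\QQ/\ZZ)$. It equals the residue of $o^{*}\alpha$
along $P$, which is zero. By purity, $\alpha\in\Br(\JJ)$.

The projector $e=1-q^{*}o^{*}$ acts on the exact sequence
$$
0\to\Big(H^{2}(\JJ,\ZZ)/\mathrm{Pic}(\JJ)\Big)\otimes\QQ/\ZZ\to\Br(\JJ)\to
H^{3}(\JJ,\ZZ)_{\mathrm{tors}}\to 0
$$
and fixes $\alpha$. The element $N_{2}\alpha$ is non-zero and lies
in the left term. So $eH^{2}(\JJ,\QQ)$ is not spanned by classes
of divisors.

Suppose that $F^{2}\cap eH^{2}(\JJ,\CC)=0$. By Hodge symmetry,
$eH^{2}(\JJ,\QQ)$ is then pure of type $(1,1)$. Its elements lift
to Hodge classes on a smooth projective compactification, so they are
classes of $\QQ$-divisors by the Lefschetz theorem, a
contradiction. Thus $\omega$ exists over $\bar{k}$. The space of
such forms is defined over $k$.
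\end{proof}

Let $R$ be the sum of all additive prime divisors if $j$ is
constant. Otherwise, let $R$ be the sum of the additive prime
divisors on which $j$ is not constant. The divisors $R$ and $D$
have no common components.

Modulo $q^{*}\Omega^{2}$ we can write $\omega=\theta\wedge dx/y$.
Since the generic fiber of $q$ is proper, $\theta$ is a rational
$1$-form on $Z$, defined over $k$. It is non-zero, since otherwise
$\omega=q^{*}o^{*}\omega=0$.

\begin{lemma}
\label{lemma:theta} We have $dj\wedge\theta=0$, and $\theta$ is a
section of
$\Omega^{1}_{Z}(\log(D+R))\otimes\OO(L-R)$.
\end{lemma}

\begin{proof}
Let $p$ and $p\tau$ be a local basis of the periods of $dx/y$.
Integrating the closed form $\omega$ over the corresponding cycles
in the fibers, we see that $p\theta$ and $p\tau\theta$ are closed.
Hence $d\tau\wedge\theta=0$, which is the first claim.

Let $z$ be a local equation of a prime divisor $P$. The invariant
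differential of the minimal equation at $P$ is
$z^{-\ell_{P}}dx/y$. So $\theta_{0}=z^{\ell_{P}}\theta$ is regular
along $P$ if $P\not\subset D$, and has at most a logarithmic pole
if $P\subset D$.

Let $P\subset R$. We can choose $\tau$ holomorphic near a general
point of $P$, because there $j$ is either constant or different
from $0$, $1728$ and $\infty$. The product $p^{12}\delta$ is a
nowhere vanishing holomorphic function of $\tau$. Therefore
$$
p=uz^{\ell_{P}-\lambda_{P}},
$$
where $u$ is a unit. The equality $d(p\theta)=0$ reads
$\lambda_{P}\,dz\wedge u\theta_{0}=z\,d(u\theta_{0})$. Since
$\lambda_{P}\ne 0$, the form $dz\wedge\theta_{0}$ vanishes along
$P$. This means that $\theta_{0}/z$ has at most a logarithmic
pole.
\end{proof}

\begin{lemma}
\label{lemma:no-integral} Every rational function $h$ on
$Z_{\bar{k}}$ with $dh\wedge\theta=0$ is constant.
\end{lemma}

\begin{proof}
Suppose not. Since $\theta$ is defined over $k$, the functions
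$h\in K$ with $dh\wedge\theta=0$ form a subfield of transcendence
degree one over $k$, algebraically closed in $K$. It defines a
fibration $g\colon Z\dasharrow T$ over $k$ onto a smooth projective
curve. By Lemma~\ref{lemma:theta}, the function $j$ is constant on
its fibers, and $R$ contains all additive divisors that are
horizontal, that is, dominate $T$.

The foliation $\FF$ by fibers of $g$ has canonical divisor
$K_{\FF}=K_{Z}-\mathrm{div}(\theta)$. A multiple of $\theta$ with
at most a logarithmic pole along a horizontal divisor is regular
along it. So Lemma~\ref{lemma:theta} gives
$$
K_{\FF}+(D+R)^{\mathrm{hor}}\leqslant K_{Z}+L+D.
$$
Let $\Gamma$ be the horizontal part of $\sum b_{P}P$. Then
$\Gamma\leqslant(D+R)^{\mathrm{hor}}+B_{0}$, and
$\deg(K_{\FF}+\Gamma)\leqslant 0$ by (\ref{equation:gap}). Both
$K_{\FF}$ and $\Gamma$ are defined over $k$, so they are
$\QQ$-Cartier and $-(K_{\FF}+\Gamma)$ is nef.

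The map $g$ is not a morphism, because $Z$ has Picard rank $1$ and
$d\geqslant 2$. As $Z$ is $\QQ$-factorial, the normalized graph
$\pi\colon\bar{Z}\to Z$ has at least one exceptional divisor $Q$.
Let $F$ be the geometric generic fiber of $\bar{Z}\to T$, and let
$\bar{\Gamma}$ be the proper transform of $\Gamma$. By
Lemma~\ref{lemma:base-locus},
$$
K_{F}+\Big(\bar{\Gamma}+\sum Q\Big)\Big\vert_{F}\leqslant
\pi^{*}\big(K_{\FF}+\Gamma\big)\Big\vert_{F}.
$$
On the other hand, $j$ is constant on $F$, so
(\ref{equation:boundary}) gives
$$
\KK_{F}\sim_{\QQ}K_{F}+\Big(\bar{\Gamma}+\sum
b_{Q}Q\Big)\Big\vert_{F}.
$$
Every $Q$ meets $F$ and has $b_{Q}<1$. Thus $\KK_{F}$ has negative
degree with respect to the ample divisor $\pi^{*}H\vert_{F}$. By
Lemma~\ref{lemma:negative}, the generic fiber of $X\dasharrow T$
is uniruled. This is impossible, because $f$ is primitive.
\end{proof}

Proposition~\ref{proposition:j-constant} follows from
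Lemmas~\ref{lemma:theta} and \ref{lemma:no-integral}.

\section{Case of constant $j$, quotient structures.}
\label{section:constant}

Suppose that the primitive structure $f$ does not belong to
$\mathfrak{B}_{n}$ over $\bar{k}$. Then either $\deg L=0$, or the
assumptions of Section~\ref{section:large} hold. If $\deg L=0$,
then the section $\delta$ has no zeros, so $j$ is constant and no
divisor is additive. Hence $j$ is constant in both cases. Let $R$
be the sum of the additive prime divisors, and let $K^{\prime}$,
$G$, $E$ and $W$ be as in Lemma~\ref{lemma:isotrivial}.

\begin{proposition}
\label{proposition:quotient} The variety $W$ is rationally
connected.
\end{proposition}

We first show that $W$ is uniruled, by the following criterion.

\begin{lemma}
\label{lemma:criterion} Let $\Sigma\geqslant R$ be a reduced
divisor, and let $B_{\Sigma}$ be the part of $B$ not contained in
$\Sigma$. Suppose that a subsheaf
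$\mathcal{A}\subset\Omega^{1}_{Z}(\log\Sigma)$, possibly zero,
satisfies
$$
\deg\mathcal{A}>\deg\big(K_{Z}+\Sigma+B_{\Sigma}\big).
$$
Then $W$ is uniruled.
\end{lemma}

\begin{proof}
Let $\pi\colon W\to Z$ be the cover, and let $\Sigma_{W}$ be the
reduced preimage of $\Sigma$. By Lemma~\ref{lemma:isotrivial}, we
have $K_{W}+\Sigma_{W}=\pi^{*}(K_{Z}+\Sigma+B_{\Sigma})$. So, with
respect to $\pi^{*}H$, the sheaf $\Omega^{1}_{W}(\log\Sigma_{W})$
has smaller degree than its subsheaf $\pi^{*}\mathcal{A}$. The
annihilator of $\pi^{*}\mathcal{A}$ in
$T_{W}(-\log\Sigma_{W})\subset T_{W}$ therefore has positive
degree, and Theorem~\ref{theorem:Miyaoka} applies.
\end{proof}

\begin{lemma}
\label{lemma:W-uniruled} The variety $W$ is uniruled.
\end{lemma}

\begin{proof}
If $\deg L=0$, apply Lemma~\ref{lemma:criterion} with $\Sigma=0$
and $\mathcal{A}=0$. So let $\deg L>0$, and let $\omega$ and
$\theta$ be the forms of Section~\ref{section:large}.

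Suppose that $\theta$, viewed as a form with values in $\OO(L)$,
has no pole along $D$. By Lemma~\ref{lemma:theta} it embeds
$\OO(R-L)$ into $\Omega^{1}_{Z}(\log R)$. We have
$\deg(R-L)>\deg(K_{Z}+R+B)$ by (\ref{equation:bounds}), so
Lemma~\ref{lemma:criterion} applies. Thus we may assume that
$\theta$ has a pole along some component of $D$.

Put $\Sigma=D+R$. Let $V\to Z_{\mathrm{reg}}\setminus\Sigma$ be
the smallest connected \'etale cover over which $J$ becomes
constant. It is cyclic of degree $2$, $3$, $4$ or $6$, since $R\ne
0$. Over $V$ we have $dx/y=p\,d\zeta$, where $d\zeta$ is a regular
form on $E$, and $p$ is a rational function on $V$ on which the
Galois group acts by a faithful character $\chi$. The pull-back of
$\omega$ to $V\times E$ is logarithmic. Contracting it with
$\partial/\partial\zeta$, we see that $\varphi=p\theta$ is a
logarithmic form on $V$. It has a pole over $D$. So $\chi$ occurs
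in $H^{1}(V,\CC)/W_{1}$. This representation is defined over $\QQ$
and is a quotient of $F^{1}$. Hence there is a non-zero
logarithmic $1$-form $\varphi^{\prime}$ on $V$ with character
$\chi^{-1}$.

We claim that $\varphi\wedge\varphi^{\prime}\ne 0$ for some such
$\varphi^{\prime}$. By Lemma~\ref{lemma:no-integral}, applied to
the symmetric functions of conjugates, every rational function $h$
on $V$ with $dh\wedge\varphi=0$ is constant. If
$\varphi^{\prime}=h\varphi$, then $dh\wedge\varphi=0$, because
both forms are closed. So if the claim fails, then $\varphi$ spans
the logarithmic $1$-forms with character $\chi^{-1}$. In that case
the cover has degree $2$, and the anti-invariant part of
$H^{1}(V,\QQ)$ is one-dimensional of type $(1,1)$. A non-zero
multiple of $\varphi$ then has periods in $2\pi i\ZZ$, so it
equals $dh/h$ for a non-constant rational function $h$. This
contradiction proves the claim.

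The form $\theta^{\prime}=p\varphi^{\prime}$ descends to $Z$. The
order of $p$ along a prime divisor $P$ is $\ell_{P}-\lambda_{P}$.
So the order of $\theta^{\prime}$ along $P$, as a rational section
of $\Omega^{1}_{Z}(\log\Sigma)$, is at least
$\ell_{P}-\lambda_{P}$. Being an integer, it is at least
$\ell_{P}$. Thus $\theta$ and $\theta^{\prime}$ give an embedding
$$
\mathcal{A}=\OO(R-L)\oplus\OO(L)\subset\Omega^{1}_{Z}(\log\Sigma).
$$
By (\ref{equation:gap}),
$$
\deg\big(K_{Z}+\Sigma+B_{0}\big)\leqslant\deg R-\deg
L<\deg R=\deg\mathcal{A},
$$
and Lemma~\ref{lemma:criterion} applies once more.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{proposition:quotient}]
Let $W\dasharrow Y$ be the maximal rationally connected fibration
of a resolution of $W$ (see IV.5 in \cite{Ko96}). Then $\dim Y<d$
by Lemma~\ref{lemma:W-uniruled}. The subfield $\bar{k}(Y)$ is
algebraically closed in $K^{\prime}$ and is preserved by
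$\mathrm{Gal}(K^{\prime}/K)$. So $\bar{k}(Y)\cap K$ defines a
fibration $Z\dasharrow T$ over $k$ with $\dim T=\dim Y$. The
geometric generic fiber of $X\dasharrow T$ has a generically
finite cover by the product of $E$ and a fiber of $W\dasharrow Y$,
so it is uniruled. Since $f$ is primitive, $Y$ is a point.
\end{proof}

Thus $f$ is of type (b) over $\bar{k}$, and the proof of
Theorem~\ref{theorem:main} is complete.

\section{Proofs of the corollaries.}
\label{section:corollaries}

\begin{proof}[Proof of Corollary~\ref{corollary:index}]
Choose $T$ as in Section~\ref{section:start}, put $k=\CC(T)$, and
suppose that $f$ belongs to $\mathfrak{B}_{n}$ over $\bar{k}$. We
must bound its index over $k$. The class $N\xi$ vanishes over
$K\bar{k}$, so it lies in $H^{1}(k,\Lambda)$, where
$\Lambda=J(K\bar{k})$.

Since $\deg L>0$, the curve $J$ is not constant, and $\Lambda$ is
finitely generated by the Lang--N\'eron theorem. The group
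$\Lambda/2\Lambda$ embeds into $H^{1}(U,J[2])$, and the torsion of
$\Lambda$ is determined by the monodromy of $J_{U}\to U$. By
Lemma~\ref{lemma:Jacobians} and generic topological triviality,
there are finitely many possibilities for the fundamental group of
$U$ with this monodromy, and hence for $\Lambda$. By Minkowski's
theorem, the image of $\mathrm{Gal}(\bar{k}/k)$ in
$\mathrm{Aut}(\Lambda)$ has bounded order. The product of this
order and the order of $\Lambda_{\mathrm{tors}}$ kills
$H^{1}(k,\Lambda)$. So $\xi$ has bounded order $r$. It comes from
a $J[r]$-torsor, and the index is at most $r^{2}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:solid}]
A solid Fano variety has no fibration with uniruled fibers over a
base of positive dimension, because a relative minimal model
program would turn it into a Mori fiber space over such a base. So
$T$ is a point in Theorem~\ref{theorem:main}. Case (a) is excluded
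by a pencil of lines, and case (b) by the map $(E\times W)/G\to
E/G$, whose general fiber is $W$. Now apply
Proposition~\ref{proposition:bounded}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary:rigid}]
By Corollary~\ref{corollary:solid} and noetherian induction, it is
enough to treat a dense open part of one family
$\mathcal{Y}\to\mathcal{Z}\to S$ of elliptic structures. We may
assume that $S$ is irreducible, that $\mathcal{Y}$ and
$\mathcal{Z}$ are smooth and projective over $S$, and that
$\mathcal{Y}_{s}$ is birational to a birationally rigid Fano
variety for a dense set of points $s$. Then
$h^{1}(\OO_{\mathcal{Y}_{s}})=h^{2}(\OO_{\mathcal{Y}_{s}})=0$ for
all $s$, so all geometric fibers have the same Picard rank.

Run a minimal model program on the geometric generic fiber. After
a generically finite base change and shrinking, it spreads out to
$\mathcal{Y}\dasharrow\mathcal{X}\to\mathcal{T}$ over $S$. Here
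each $\mathcal{Y}_{s}\dasharrow\mathcal{X}_{s}$ is a birational
contraction onto a terminal variety, it contracts the same number
of divisors as on the generic fiber, and $-K_{\mathcal{X}_{s}}$ is
ample over $\mathcal{T}_{s}$. Rigidity forces $\mathcal{T}=S$. So
$\mathrm{Cl}(\mathcal{X}_{s})$ has rank $1$, and $\mathcal{X}_{s}$
is a Mori fiber space. A relatively very ample divisor on
$\mathcal{Z}$ gives linear systems
$\mathcal{M}_{s}\sim_{\QQ}-\kappa K_{\mathcal{X}_{s}}$ that define
the elliptic structures, and after shrinking $\kappa$ does not
depend on $s$. If $X$ is birationally rigid and birational to
$\mathcal{Y}_{s}$, then $X\cong\mathcal{X}_{s}$, which gives
$\sigma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bi19}
C.\,Birkar, \emph{Anti-pluricanonical systems on Fano varieties}\\
Annals of Mathematics \textbf{190} (2019), 345--463

\bibitem{Bi21}
C.\,Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}\\
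Annals of Mathematics \textbf{193} (2021), 347--405

\bibitem{BCHM}
C.\,Birkar, P.\,Cascini, C.\,Hacon, J.\,McKernan, \emph{Existence of minimal models for varieties of log general type}\\
Journal of the American Mathematical Society \textbf{23} (2010), 405--468

\bibitem{BDS24}
C.\,Birkar, G.\,Di Cerbo, R.\,Svaldi, \emph{Boundedness of elliptic Calabi--Yau varieties with a rational section}\\
Journal of Differential Geometry \textbf{128} (2024), 463--519

\bibitem{Ch07}
I.\,Cheltsov, \emph{Elliptic structures on weighted three-dimensional Fano hypersurfaces}\\
Izvestiya: Mathematics \textbf{71} (2007), 765--862

\bibitem{ChPa06}
I.\,Cheltsov, J.\,Park, \emph{Weighted Fano threefold hypersurfaces}\\
Journal f\"ur die Reine und Angewandte Mathematik \textbf{600} (2006), 81--116

\bibitem{ChTs26}
I.\,Cheltsov, Yu.\,Tschinkel, \emph{Potential density of rational points on sextic double solids}\\
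arXiv:2610.07479 (2026)

\bibitem{CTSk21}
J.-L.\,Colliot-Th\'el\`ene, A.\,Skorobogatov, \emph{The Brauer--Grothendieck group}\\
Springer, Cham (2021)

\bibitem{CoDo89}
F.\,Cossec, I.\,Dolgachev, \emph{Enriques surfaces I}\\
Progress in Mathematics \textbf{76}, Birkh\"auser, Boston (1989)

\bibitem{De71}
P.\,Deligne, \emph{Th\'eorie de Hodge II}\\
Publications Math\'ematiques de l'IH\'ES \textbf{40} (1971), 5--57

\bibitem{Do66}
I.\,Dolgachev, \emph{Rational surfaces with a pencil of elliptic curves}\\
Izvestiya Akademii Nauk SSSR, Seriya Matematicheskaya \textbf{30} (1966), 1073--1100

\bibitem{DoGr94}
I.\,Dolgachev, M.\,Gross, \emph{Elliptic threefolds I: Ogg--Shafarevich theory}\\
Journal of Algebraic Geometry \textbf{3} (1994), 39--80

\bibitem{Dr17}
S.\,Druel, \emph{On foliations with nef anti-canonical bundle}\\
Transactions of the American Mathematical Society \textbf{369} (2017), 7765--7787

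\bibitem{EFGMS}
P.\,Engel, S.\,Filipazzi, F.\,Greer, M.\,Mauri, R.\,Svaldi, \emph{Boundedness of some fibered K-trivial varieties}\\
arXiv:2507.00973 (2025)

\bibitem{GKKP}
D.\,Greb, S.\,Kebekus, S.\,Kov\'acs, T.\,Peternell, \emph{Differential forms on log canonical spaces}\\
Publications Math\'ematiques de l'IH\'ES \textbf{114} (2011), 87--169

\bibitem{Gr94}
M.\,Gross, \emph{A finiteness theorem for elliptic Calabi--Yau threefolds}\\
Duke Mathematical Journal \textbf{74} (1994), 271--299

\bibitem{HMX14}
C.\,Hacon, J.\,McKernan, C.\,Xu, \emph{ACC for log canonical thresholds}\\
Annals of Mathematics \textbf{180} (2014), 523--571

\bibitem{KST07}
S.\,Kebekus, L.\,Sol\'a Conde, M.\,Toma, \emph{Rationally connected foliations after Bogomolov and McQuillan}\\
Journal of Algebraic Geometry \textbf{16} (2007), 65--81

\bibitem{Ko96}
J.\,Koll\'ar, \emph{Rational curves on algebraic varieties}\\
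Springer, Berlin (1996)

\bibitem{Mi87}
Y.\,Miyaoka, \emph{Deformations of a morphism along a foliation and applications}\\
Proceedings of Symposia in Pure Mathematics \textbf{46} (1987), 245--268

\bibitem{MiMo86}
Y.\,Miyaoka, S.\,Mori, \emph{A numerical criterion for uniruledness}\\
Annals of Mathematics \textbf{124} (1986), 65--69

\bibitem{Ry06}
D.\,Ryder, \emph{Classification of elliptic and K3 fibrations birational to some $\mathbb{Q}$-Fano $3$-folds}\\
Journal of Mathematical Sciences, The University of Tokyo \textbf{13} (2006), 13--42

\bibitem{Ve76}
J.-L.\,Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}\\
Inventiones Mathematicae \textbf{36} (1976), 295--312

\end{thebibliography}
\end{document}
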